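\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1.08in]{geometry}
\usepackage[colorlinks,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\LP}{LP}
\DeclareMathOperator{\Reg}{Reg}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\iu}{\mathrm i}

\title[Root discriminants beyond $4\pi e^\gamma$]
{The asymptotic root discriminant of number fields exceeds $4\pi e^{\gamma}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

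\begin{document}

\begin{abstract}
In the 1970s, work of Odlyzko, Serre, and Poitou showed that a number field of
large degree $n$ with $r_1$ real places has root discriminant at least
$(1-o(1))\,4\pi e^{\gamma+r_1/n}$. Larger constants follow from the generalized
Riemann hypothesis. We prove unconditionally that this bound can be multiplied
by an absolute constant greater than one. We deduce this from a bound for the
smallest ideal in an arbitrary ideal class, which raises Zimmert's constants
$50.7$ and $19.9$ strictly past
\[
 4\pi e^{1+\gamma}=60.83\ldots\qquad\text{and}\qquad 4\pi e^{\gamma}=22.38\ldots.
\]

The proof carries Salmon's half-disk Dirichlet problem for binary codes over to
the critical strip. Its normal derivative shows that these two constants are
the exact limit of the linear program attached to Hecke's functional equation.
To pass the limit, we raise the boundary data on one band of frequencies. The
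resulting oscillation is controlled by a van der Corput estimate that is
uniform in the degree.
\end{abstract}

\maketitle
\begingroup
\small
\tableofcontents
\endgroup

\section{Introduction}

Let $K$ be a number field of degree $n=r_1+2r_2$, and let $d_K$ be the absolute
value of its discriminant. For an ideal class $\cC$, the notation $\fa\in\cC$
will always refer to integral ideals. Put
\begin{equation}
 x_\fa=\frac{N\fa}{\sqrt{d_K}},\qquad
 \mathsf M(r_1,r_2)=\sup_{K,\,\cC}\ \min_{\fa\in\cC}x_\fa,
\end{equation}
where $K$ runs over the fields of signature $(r_1,r_2)$. Thus
$\mathsf M(r_1,r_2)$ is the best possible Minkowski constant. Since $N\fa\geq1$,
it also bounds discriminants:
\begin{equation}
 d_K\geq\mathsf M(r_1,r_2)^{-2}.
 \label{eq:disc}
\end{equation}
With $\gamma$ denoting Euler's constant, define
\begin{equation}
 \alpha=\frac{r_1}n,\qquad
 \ell=\ell(\alpha)=-\frac12\bigl(\log4\pi+\gamma+\alpha\bigr).
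\end{equation}
Odlyzko's unconditional bound, in the form obtained from Weil's explicit formula
by Serre and Poitou, is $d_K\geq e^{-2n\ell-o(n)}$ \cite{Odl77,Poi77}. Under
the generalized Riemann hypothesis (GRH), the constants $4\pi e^{1+\gamma}$ and
$4\pi e^\gamma$ in it become $8\pi e^{\gamma+\pi/2}=215.3\ldots$ and
$8\pi e^\gamma=44.7\ldots$. Narrowing this gap without a hypothesis on the
zeros is a long-standing problem; see the survey \cite{Odl90}. To our knowledge,
the following theorem gives the first gain in the unconditional constants since
that work.

\begin{theorem}[small ideals]
\label{thm:main}
There are absolute constants $\varepsilon>0$ and $n_0$ such that, for
$n\geq n_0$,
\begin{equation}
 \boxed{\mathsf M(r_1,r_2)\leq e^{n(\ell-\varepsilon)}
 =e^{-\varepsilon n}\,(4\pi e^{1+\gamma})^{-r_1/2}(4\pi e^\gamma)^{-r_2}.}
\end{equation}
\end{theorem}

\begin{corollary}[discriminants]
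\label{cor:disc}
Every number field of degree $n\geq n_0$ satisfies
\begin{equation}
 d_K^{1/n}\geq e^{2\varepsilon}\cdot4\pi e^{\gamma+r_1/n}.
\end{equation}
In particular, only finitely many number fields have root discriminant at most
$4\pi e^{\gamma+\varepsilon}$.
\end{corollary}

The constant $\varepsilon$ is effective, but we do not compute it. The value
given by the proof is far too small to change the decimals printed here, and
the GRH constants remain out of reach.

Its positivity does cross the limit of a method. Hecke's functional equation
and the nonnegativity of Dirichlet coefficients give a linear programming bound
$\mathsf M(r_1,r_2)\leq\LP(r_1,r_2)$, defined in Section~\ref{sec:strip}. We
determine its exponent.

\begin{theorem}[linear programming exponent]
\label{thm:LP}
As $n\to\infty$, uniformly in the signature,
\begin{equation}
 \frac1n\log\LP(r_1,r_2)=\ell(\alpha)+o(1).
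\end{equation}
\end{theorem}

The model for Theorem~\ref{thm:LP} is Salmon's determination of the half-rate
point of Delsarte's program \cite{Sal26a}. There a functional equation bounds a
generating polynomial on both boundary arcs of a half-disk. The constant
$\frac12-\frac1\pi$ appears as the least normal derivative of the harmonic
majorant, and Cauchy's formula converts the majorant into mass concentration.
Salmon later extended the argument to all rates \cite{Sal26b}. Its Euclidean
predecessor is OpenAI's Chapter~1 \cite{OAI26}, which works with Mellin
transforms in a strip. A connection between sign uncertainty and discriminants
was already observed by Bourgain, Clozel, and Kahane \cite{BCK10}.

For ideal classes, the best earlier asymptotic bound known to us is Zimmert's
\cite{Zim81}, who introduced the functional equation of the partial zeta
function into this problem. De la Maza refined his bounds in small degree
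\cite{Maz02}. The table records bounds of the form
$\mathsf M(r_1,r_2)\leq A^{-r_1/2}B^{-r_2}e^{o(n)}$.
\begin{center}
\small
\begin{tabular}{@{}lll@{}}
\toprule
source & $A$ & $B$\\
\midrule
Minkowski & $7.38\ldots$ & $5.80\ldots$\\
Rogers, Mulholland \cite{Rog50,Mul60} & $32.5\ldots$ & $15.7\ldots$\\
Zimmert \cite{Zim81} & $50.7$ & $19.9$\\
optimum of the linear program (Theorem~\ref{thm:LP})
 & $60.83\ldots$ & $22.38\ldots$\\
Theorem~\ref{thm:main} & $e^{2\varepsilon}\cdot60.83\ldots$
 & $e^{2\varepsilon}\cdot22.38\ldots$\\
\bottomrule
\end{tabular}
\end{center}
Zimmert also reached Odlyzko's constants for at least one of the two classes
$\cC$ and $[\mathfrak d]\cC^{-1}$, where $\mathfrak d$ is the different.

The step with no counterpart in \cite{Sal26a} is the passage beyond the linear
program. The Poisson kernel of the strip is positive everywhere. Raising the
boundary data near any fixed height $T$ therefore lowers the critical normal
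derivative by an amount independent of $n$. The test function then loses its
sign, but only through an oscillation of frequency about $T$, located where
$x_\fa^{1/n}$ is of order $T^{1/2}$. Ideals in a class come from points of a
lattice, and lattice points can be translated. Differencing gives a saving
$(CT^{-1/40})^n$ as soon as $x_\fa^{1/n}$ exceeds $T^{2/5}$, and for a large
constant $T$ this outweighs every loss of the form $C^n$.

Heath-Brown applied van der Corput's method in $n$ variables to the zeta
function of a fixed field \cite{HB88}. We use the same method in the opposite
regime, with bounded height and growing degree. The general form of our test
functions, a gamma factor times an exponential and a polynomial whose sign is
read off at a saddle point, follows \cite[Chapter~1]{OAI26}.

In outline, if $\Phi$ denotes the normalized logarithm of the gamma factor minus
the solution of the Dirichlet problem, and $Q$ denotes the change caused by
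raising the data, then
\begin{equation}
\begin{gathered}
 \Phi'(1)=\ell
 \ \Longrightarrow\ \LP(r_1,r_2)=e^{n\ell+o(n)},\\[1mm]
 \bigl(\Phi'(1)+Q'(1)=\ell-2\varepsilon\bigr)\ \text{and}\
 \bigl(\tfrac25<\tfrac12\bigr)
 \ \Longrightarrow\ \mathsf M(r_1,r_2)\leq e^{n(\ell-\varepsilon)}.
\end{gathered}
\end{equation}
Throughout, $C$ is an absolute constant that may change from line to line. In
particular, it never depends on the field or on its degree.

\section*{Use of generative artificial intelligence}

This paper was written by an AI language model and has not been checked by a
human reader. The number-theoretic history and its decimal constants were not
rechecked against the original publications. No proof depends on them or on a
machine computation.

\section{Exponential sums over an ideal class}
\label{sec:sums}

Identify $V=K\otimes\RR=\prod_{v\mid\infty}K_v$ with Euclidean $\RR^n$, and put
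\[
 e_v=[K_v:\RR],\qquad \|x\|=\max_v|x_v|,\qquad N(x)=\prod_v|x_v|^{e_v}.
\]
Fourier transforms have kernel $e^{-2\pi\iu\xi\cdot x}$, and $L^*$ is the dual
of a lattice $L$. We write
\begin{equation}
 \kappa=2^{r_1}(2\pi)^{r_2}\Reg_K/w_K,
\end{equation}
where $\Reg_K$ is the regulator and $w_K$ is the number of roots of unity.

\subsection{Lattice preliminaries}

\begin{definition}
A lattice $L\subset V$ is \emph{admissible} if it has covolume $2^{-r_2}$ and
$N(x)\geq10^{-n}$ for every nonzero $x\in L$.
\end{definition}

\begin{lemma}
\label{lem:count}
If $L$ is admissible, $R\geq1$, and $B>0$, then
\begin{gather}
 R^n\leq\#\{x\in L:\|x\|\leq R\}\leq(21R)^n,
 \label{eq:count}\\
 \sum_{\xi\in L^*}\prod_v\Bigl(1+\frac{|\xi_v|}B\Bigr)^{-3}
 \leq\bigl(C(1+B)\bigr)^n.
 \label{eq:dual-count}
\end{gather}
\end{lemma}

\begin{proof}
Since $\|x\|^n\geq N(x)$, distinct points of $L$ are at distance at least $1/10$
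in the norm $\|\cdot\|$. Comparing volumes gives the upper bound in
\eqref{eq:count}. By averaging, some translate of $\{\|x\|\leq R/2\}$ contains
at least $R^n(\pi/2)^{r_2}$ points of $L$. Subtracting one of them from all of
them gives the lower bound.

On each of $\RR$ and $\CC$, fix a smooth function supported in $|x|<1/10$ whose
Fourier transform is nonnegative, and at least $1$ on the unit ball. A multiple
of the convolution square of a narrow even bump will do. Let $\rho$ be the
product of these functions over the places. For every $z\in V$, Poisson
summation gives
\[
 \sum_{\xi\in L^*}\widehat\rho(\xi-z)=2^{-r_2}\rho(0)\leq C^n.
\]
So each unit cube contains at most $C^n$ points of $L^*$. Tile $V$ by unit cubes
and bound the summand of \eqref{eq:dual-count} by its supremum on each cube. The
resulting sum factors over the places, and the factor at $v$ is at most
$C(1+B)^{e_v}$.
\end{proof}

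The next lemma is the usual stationary phase bound in one or two variables.

\begin{lemma}
\label{lem:phase}
Let $j\in\{1,2\}$. Let $w$ be a smooth function on $\RR^j$ supported in
$1\leq|x|\leq2$, and let $\phi$ be real and smooth on $\frac12<|x|<3$. Suppose
that $w$, $\nabla\phi$, and their derivatives of order at most five are bounded
by $D$, and that $|\det\nabla^2\phi|\geq1/D$. Then, for $\lambda\in\RR$,
\begin{equation}
 \bigl|\widehat{we^{\iu\lambda\phi}}(\xi)\bigr|
 \ll_D(1+|\lambda|)^{-j/2}\Bigl(1+\frac{|\xi|}{1+|\lambda|}\Bigr)^{-3}.
\end{equation}
\end{lemma}

\begin{proof}
If $|\xi|$ exceeds a large multiple of $1+|\lambda|$, four integrations by parts
give the bound $O_D(|\xi|^{-4})$, which suffices. It remains to prove the bound
$O_D((1+|\lambda|)^{-j/2})$ for all $\xi$. After a partition of unity with
$O_D(1)$ pieces, we may assume that $w$ is supported in a small ball on which
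$|\nabla\phi(x+u)-\nabla\phi(x)|\gg_D|u|$. The squared modulus of the transform
is at most
\[
 \int_{|u|\leq1}\left|\int w(x+u)\overline{w(x)}
 e^{\iu\lambda(\phi(x+u)-\phi(x))}\,dx\right|du
 \ll_D\int_{|u|\leq1}\frac{du}{(1+|\lambda u|)^{3}}
 \ll(1+|\lambda|)^{-j},
\]
by three integrations by parts in $x$.
\end{proof}

Suppose that $\Xi=\prod_vw_ve^{\iu\lambda_v\phi_v}$, that each factor satisfies
Lemma~\ref{lem:phase} with an absolute $D$, and that $|\lambda_v|\leq\Lambda$.
For admissible $L$ and $Y\geq1$, Poisson summation and \eqref{eq:dual-count} with
$B=(1+\Lambda)/Y$ give
\begin{equation}
 \Bigl|\sum_{x\in L}\Xi(x/Y)\Bigr|
 \leq(CY)^n\Bigl(1+\frac\Lambda Y\Bigr)^n\prod_v(1+|\lambda_v|)^{-e_v/2}.
 \label{eq:Poisson-bound}
\end{equation}

\subsection{Differencing uniformly in the degree}

On each of $\RR$ and $\CC$, fix a smooth $W_v\geq0$ supported in
$1\leq|x|\leq2$ with $\int W_v(x)|x|^{-e_v}dx=1$. Put $W=\prod_vW_v$.

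\begin{lemma}
\label{lem:Weyl}
There is an absolute $T_0\geq2$ with the following property. Let $T\geq T_0$,
let $s=b+\iu t$ with $1\leq b\leq2$ and $T\leq|t|\leq2T$, and put
$F=WN^{-s}$. For every admissible $L$ and every $Y\geq T^{2/5}$,
\begin{equation}
 \Bigl|\sum_{x\in L}F(x/Y)\Bigr|\leq(CYT^{-1/40})^n\leq e^{-3n}Y^n.
\end{equation}
\end{lemma}

\begin{proof}
Call the sum $S$. At a complex place, the real part of a holomorphic function
$\varphi$ has Hessian determinant $-|\varphi''|^2$. Hence $\log|x|$ satisfies
Lemma~\ref{lem:phase} at both kinds of places. For $Y\geq T^{3/5}$,
Equation~\eqref{eq:Poisson-bound} with $\lambda_v=-e_vt$ gives
\[
 |S|\leq\bigl(CYT^{-1/2}(1+T/Y)\bigr)^n\leq(CYT^{-1/10})^n.
\]

Now let $T^{2/5}\leq Y\leq T^{3/5}$. Put $R=T^{1/20}$ and
$\mathcal Z=\{z\in L:\|z\|\leq R\}$. Then
$|\mathcal Z|S=\sum_{x\in L}\sum_{z\in\mathcal Z}F((x+z)/Y)$, and only points
with $\|x\|\leq3Y$ contribute. Cauchy--Schwarz and \eqref{eq:count} give
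\begin{equation}
 |S|^2\leq\frac{(CY)^n}{|\mathcal Z|^2}\sum_{z,z'\in\mathcal Z}
 \Bigl|\sum_{x\in L}F\Bigl(\frac{x+z-z'}Y\Bigr)
 \overline{F\Bigl(\frac xY\Bigr)}\Bigr|.
 \label{eq:differencing}
\end{equation}
The terms with $z=z'$ contribute at most $(CY)^{2n}R^{-n}$.

For $z\ne z'$, put $u=(z-z')/Y$. Admissibility gives $N(u)\geq(10Y)^{-n}$, so no
coordinate of $u$ vanishes. Also $\|u\|\leq2R/Y\leq1/4$ for large $T$. At the
place $v$, the function $F(x+u)\overline{F(x)}$ has phase $\lambda_v\phi_v$, where
\[
 \lambda_v=-e_vt|u_v|,\qquad \phi_v=\re\varphi_v,\qquad
 \varphi_v(x)=|u_v|^{-1}\log(1+u_v/x).
\]
We have
\[
 \varphi_v'(x)=-\frac{u_v}{|u_v|}\,\frac1{x(x+u_v)},\qquad
 \varphi_v''(x)=\frac{u_v}{|u_v|}\,\frac{2x+u_v}{x^2(x+u_v)^2},
\]
so Lemma~\ref{lem:phase} applies with an absolute $D$. Moreover,
\[
 |\lambda_v|\leq8TR/Y,\qquad
 \prod_v|\lambda_v|^{e_v}\geq T^nN(u)\geq(T/10Y)^n.
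\]
By \eqref{eq:Poisson-bound}, the inner sum in \eqref{eq:differencing} is at most
\[
 (CY)^n\bigl(Y^{1/2}T^{-1/2}+RT^{1/2}Y^{-3/2}\bigr)^n
 \leq(CY)^n\bigl(T^{-1/5}+T^{-1/20}\bigr)^n.
\]
Thus $|S|^2\leq(CY)^{2n}T^{-n/20}$. Finally, enlarge $T_0$ until
$CT_0^{-1/40}\leq e^{-3}$.
\end{proof}

\subsection{From lattices to ideals}

\begin{proposition}[cancellation in the tail]
\label{prop:tail}
For each $T\geq T_0$ and each signature, there is a function
$\chi:(0,\infty)\to[0,1]$, equal to $1$ on $[(2T^{2/5})^n,\infty)$, with the
following property. If $x_\fa\geq10^{-n}$ for every $\fa\in\cC$, then
\begin{equation}
 \Bigl|\sum_{\fa\in\cC}\chi(x_\fa)\,x_\fa^{-b-\iu t}\Bigr|
 \leq\frac{\kappa\,e^{-3n}}{b-1}
 \qquad(1<b\leq2,\ T\leq|t|\leq2T).
\end{equation}
\end{proposition}

\begin{proof}
Choose an ideal $\mathfrak b$ in $\cC^{-1}$ and put
$L=(N\mathfrak b\sqrt{d_K})^{-1/n}\mathfrak b\subset V$. This lattice has
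covolume $2^{-r_2}$. The orbits of the unit group $U$ on $L\setminus\{0\}$
correspond bijectively to the ideals $\fa\in\cC$, with $N(x)=x_\fa$. Hence $uL$
is admissible for every $u$ in $V^1=\{N=1\}$.

Let $du$ be the Haar measure on $V^1$ for which $dx/N(x)=du\,dr/r$ when
$x=r^{1/n}u$. By the definition of the regulator, $V^1/U$ has measure
$2^{r_1}\pi^{r_2}\Reg_K/w_K\leq\kappa$. Put $Y_0=T^{2/5}$ and
\[
 \chi(r)=\int_{N(x)\leq r/Y_0^n}W(x)\frac{dx}{N(x)}
 =\int_{Y_0}^\infty\int_{V^1}W\Bigl(\frac{r^{1/n}u}Y\Bigr)\,du\,\frac{n\,dY}Y.
\]
The measure $W\,dx/N$ has mass one and is supported where $N\leq2^n$, so $\chi$
has the stated values. With $s=b+\iu t$, unfolding gives
\[
 \sum_{\fa\in\cC}\chi(x_\fa)x_\fa^{-s}
 =\int_{Y_0}^\infty Y^{-ns}\int_{V^1/U}\sum_{x\in uL}F(x/Y)\,du\,\frac{n\,dY}Y.
\]
Everything converges absolutely because $b>1$. Now apply Lemma~\ref{lem:Weyl}
and use $\int_1^\infty Y^{n(1-b)}n\,dY/Y=1/(b-1)$.
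\end{proof}

\section{The critical-strip uncertainty principle}
\label{sec:strip}

Write $s=\sigma+\iu t$ and $\cS_b=\{1-b\leq\sigma\leq b\}$. The two edges of this
strip take the place of the two boundary arcs in \cite[Section~3]{Sal26a}. The
gamma factor of the field is
\begin{equation}
 G(s)=\bigl(\pi^{-s/2}\Gamma(s/2)\bigr)^{r_1}
 \bigl(2(2\pi)^{-s}\Gamma(s)\bigr)^{r_2}.
\end{equation}

\subsection{The Dirichlet problem}

For $\sigma>0$, put $g=\frac1n\log G$. The series
$(\log\Gamma)''(s)=\sum_{j\geq0}(s+j)^{-2}$ gives
\begin{equation}
 g''(s)=\int_0^\infty y\,k(y)e^{-(s-1/2)y}\,dy,\qquad
 k(y)=\frac1{4\sinh(y/2)}+\frac\alpha{4\cosh(y/2)}.
\end{equation}
For $1\leq b\leq2$, put $h=b-\frac12$ and $\nu(y)=k(y)/\cosh hy$, and define
\begin{equation}
 H_b(s)=\int_0^\infty\nu(y)e^{-hy}\,\frac{\cosh((s-\frac12)y)-1}y\,dy,
 \qquad \Phi_b=g-H_b.
\end{equation}
The function $H_b$ is holomorphic near $\cS_b$, is $O(1+|s|^2)$ on $\cS_b$, and
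satisfies $H_b(1-s)=H_b(s)$. Also put
\[
 \Delta(\sigma,t)=\Phi_b(\sigma)-\re\Phi_b(\sigma+\iu t),\qquad
 \omega(t)=\tfrac14\log(1+t^2/4).
\]
Part (i) below says that, up to a constant, $\re H_b$ solves the Dirichlet
problem on $\cS_b$ with data $\re g(b+\iu t)$ on both edges.

\begin{lemma}[Dirichlet-to-Neumann profile of the strip]
\label{lem:strip}
Let $0<\sigma\leq b$ and $t\in\RR$.
\begin{enumerate}
\item[(i)] We have $\Delta(b,t)=0$ and $\Delta(\sigma,t)\geq(b-\sigma)\omega(t)$.
If $\sigma\leq b/2$, then also $\Delta(\sigma,t)\geq\frac18\log(1+t^2/\sigma^2)$.
\item[(ii)] We have $\re\Phi_b'(\sigma+\iu t)\geq\Phi_b'(\sigma)+\omega(t)$.
\item[(iii)] We have $\Phi_b''(b)=0$, and
$|\Phi_b^{(j)}(\sigma+\iu t)|\leq C\sigma^{-j}$ for $j=2,3$.
\item[(iv)] We have $\Phi_1'(1)=\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identity $e^{-zy}\cosh hy-e^{-hy}\cosh zy=\sinh((h-z)y)$, with
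$z=s-\frac12$, gives
\begin{equation}
 \Phi_b''(s)=\int_0^\infty y\,\nu(y)\sinh((b-s)y)\,dy.
 \label{eq:Phi-second}
\end{equation}
Integrating from the point $b$ and taking real parts, we obtain
\begin{align*}
 \re\Phi_b'(\sigma+\iu t)-\Phi_b'(\sigma)
 &=\int_0^\infty\nu(y)\cosh((b-\sigma)y)(1-\cos ty)\,dy,\\
 \Delta(\sigma,t)
 &=\int_0^\infty\nu(y)\sinh((b-\sigma)y)\frac{1-\cos ty}y\,dy.
\end{align*}
We use the elementary facts
\[
 \frac{e^{-by}}{2(1-e^{-y})}\leq\nu(y)\leq\frac{2e^{-by}}{1-e^{-y}},
 \qquad
 \int_0^\infty e^{-py}\frac{1-\cos ty}y\,dy
 =\frac12\log\Bigl(1+\frac{t^2}{p^2}\Bigr).
\]
The lower bound for $\nu$ gives $\nu(y)\geq e^{-2y}/(2y)$. This proves (ii) and
the first inequality in (i). If $\sigma\leq b/2$, then $2(b-\sigma)\geq1$, so
$\nu(y)\sinh((b-\sigma)y)\geq e^{-\sigma y}/4$. This proves the second. The upper
bound for $\nu$ and \eqref{eq:Phi-second} prove (iii).

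For (iv), the values of $\Gamma'/\Gamma$ at $\frac12$ and $1$ give
$g'(1)=-\frac12(\log2\pi+\gamma+\alpha\log2)$. The substitution $u=\tanh(y/2)$
gives
\[
 H_1'(1)=\int_0^\infty k(y)e^{-y/2}\tanh(y/2)\,dy
 =\frac12\int_0^1\frac{1+\alpha u}{1+u}\,du
 =\frac{\log2+\alpha(1-\log2)}2.
\]
The difference is $\ell$.
\end{proof}

\subsection{The linear program}

Put $Z_\cC(s)=\sum_{\fa\in\cC}x_\fa^{-s}$ and
$\cC^*=[\mathfrak d]\cC^{-1}$. We use Hecke's theorem in the following form
\cite[Chapter~VII, \S5]{Neu99}. The series converges for $\sigma>1$. The function
$GZ_\cC$ continues meromorphically to $\CC$ and satisfies
\begin{equation}
 G(s)Z_\cC(s)=G(1-s)Z_{\cC^*}(1-s).
 \label{eq:Hecke}
\end{equation}
Its only poles are simple poles at $1$ and $0$, with residues $\kappa G(1)$ and
$-\kappa G(1)$. Away from these poles it is bounded in vertical strips.

\begin{definition}
A \emph{test function} is a function $E$ that, for some $1<a<2$, is holomorphic
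near $\cS_a$, is of finite order on $\cS_a$, is real on the real axis, and
satisfies
\[
 |E(s)G(s)|+|E(1-s)G(s)|=O(|t|^{-2})\qquad(2-a\leq\sigma\leq a).
\]
For $x>0$, put
\begin{equation}
 f(x)=\frac1{2\pi\iu}\int_{(a)}E(s)G(s)x^{-s}\,ds,\qquad
 f^*(x)=\frac1{2\pi\iu}\int_{(a)}E(1-s)G(s)x^{-s}\,ds.
 \label{eq:f}
\end{equation}
We call $E$ \emph{feasible at $X$} if $E(1)>E(0)$, $f^*\geq0$ everywhere, and
$f\leq0$ on $[X,\infty)$. Let $\LP(r_1,r_2)$ be the infimum of the $X>0$ at which
some test function is feasible.
\end{definition}

\begin{lemma}[summation formula]
\label{lem:summation}
Every test function satisfies
\begin{equation}
 \sum_{\fa\in\cC}f(x_\fa)
 =\kappa G(1)\bigl(E(1)-E(0)\bigr)+\sum_{\fa\in\cC^*}f^*(x_\fa).
\end{equation}
Consequently, $\mathsf M(r_1,r_2)\leq\LP(r_1,r_2)$.
\end{lemma}

\begin{proof}
By \eqref{eq:Hecke}, the function $EGZ_\cC$ is $O(|t|^{-2})$ on both edges of
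$\cS_a$. The Phragm\'en--Lindel\"of principle extends this bound across the strip
for $|t|\geq1$. Move its integral from the right edge to the left edge, collect
the two residues, and apply \eqref{eq:Hecke}. If $E$ is feasible at $X$, the
right side of the formula is positive, so $x_\fa<X$ for some $\fa\in\cC$.
\end{proof}

\subsection{Mass concentration}

The next statement and its proof are the analogues of
\cite[Theorem~3.4]{Sal26a}, with Mellin inversion in place of Cauchy's formula.

\begin{theorem}
\label{thm:mass}
Let $n\geq8$, let $E$ be a test function, and put $u=f-f^*$. For every $X>0$,
\begin{equation}
 \int_0^X|u(x)|\,dx\leq Cn^{1/3}\bigl(Xe^{-n\ell}\bigr)^{n^{-1/3}}
 \int_0^\infty|u(x)|\,dx.
\end{equation}
\end{theorem}

\begin{proof}
Shifting the line in \eqref{eq:f} gives $u(x)=O(\min\{x^{-a},x^{a-2}\})$. Thus
$u$ is integrable, and its Mellin transform on $\sigma=1$ is
$M(s)=G(s)(E(s)-E(1-s))$. Normalize so that $\int|u|=1$; then
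$|M(1+\iu t)|\leq1$. The function
\[
 M(s)e^{-n\Phi_1(s)}=\bigl(E(s)-E(1-s)\bigr)e^{nH_1(s)}
\]
is holomorphic and of finite order on $\cS_1$, and it changes sign under
$s\mapsto1-s$. By Lemma~\ref{lem:strip}(i), its modulus is at most
$e^{-n\Phi_1(1)}$ on both edges, and therefore inside. Hence
\[
 |M(1-\delta+\iu t)|\leq
 \exp n\bigl(\Phi_1(1-\delta)-\Phi_1(1)-\delta\omega(t)\bigr)
 \qquad(0\leq\delta\leq\tfrac12).
\]
This bound lets us move the inversion integral to $\sigma=1-\delta$ with
$\delta=n^{-1/3}$. There $n\delta\geq4$, so $\int e^{-n\delta\omega(t)}dt\leq2\pi$.
Parts (iii) and (iv) of Lemma~\ref{lem:strip} give
$\Phi_1(1-\delta)-\Phi_1(1)\leq-\delta\ell+C\delta^3$. We conclude that
$|u(x)|\leq Cx^{\delta-1}e^{-n\delta\ell}$, and we integrate over $(0,X)$.
\end{proof}

\begin{corollary}
\label{cor:LP-lower}
For $n\geq8$, we have $\log\LP(r_1,r_2)\geq n\ell-Cn^{1/3}\log n$.
\end{corollary}

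\begin{proof}
If $E$ is feasible at $X$, then $u\leq0$ on $[X,\infty)$ and
$\int u=G(1)(E(1)-E(0))>0$. So $(0,X)$ carries more than half of $\int|u|$, and
Theorem~\ref{thm:mass} applies.
\end{proof}

\section{Construction of test functions with threshold below
\texorpdfstring{$\ell$}{l}}
\label{sec:construction}

We choose, in this order, a height $T$, a boundary function $q$, a small
number $\eta$, and a large degree $n$. Every choice is uniform in
$\alpha\in[0,1]$.

\subsection{Raising the boundary data}

The quantity $\Phi_b'(\sigma)$ is continuous in $(b,\sigma,\alpha)$, and so it is
bounded for $\frac12\leq\sigma\leq b\leq2$ with $b\geq1$. Since
$\omega(T)\geq\frac12\log(T/2)$ and $\frac25<\frac12$,
Lemma~\ref{lem:strip}(ii) lets us fix an absolute $T\geq T_0$ such that
\begin{equation}
 \re\Phi_b'(\sigma+\iu t)\geq\log(2T^{2/5})+3
 \qquad(\tfrac12\leq\sigma\leq b,\ |t|\geq T)
 \label{eq:T}
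\end{equation}
for all $1\leq b\leq2$. Put $J=\{t:T\leq|t|\leq2T\}$.

Let $q:\RR\to[0,1]$ be smooth, even, and supported in the interior of $J$. Write
$q(t)=\int_0^\infty\widetilde q(y)\cos ty\,dy$, where $\widetilde q$ is a Schwartz
function. After multiplying $q$ by a small positive constant, we may assume that
\begin{equation}
 \int_0^\infty|\widetilde q(y)|\,y^j\coth y\,dy\leq\frac1{32}\qquad(j=1,2,3).
 \label{eq:q-small}
\end{equation}
We allow $q=0$. On $\cS_b$, define
\begin{equation}
 Q_b(s)=\int_0^\infty\widetilde q(y)\,\frac{\sinh((s+b-1)y)}{\sinh2hy}\,dy.
\end{equation}
This function is holomorphic in the interior and smooth up to the boundary. Its
real part is bounded, equals $q(t)$ on the right edge, and vanishes on the left
edge. In particular $Q_b(b)=Q_b(1-b)=0$. By \eqref{eq:q-small},
$|Q_b^{(j)}|\leq1/32$ on $\cS_b$ for $j=1,2,3$.

\begin{lemma}
\label{lem:Q}
Put
\[
 \varepsilon_q=\frac\pi4\int_\RR\frac{q(t)}{\sinh^2(\pi t/2)}\,dt.
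\]
Then $Q_b'(\sigma)\to-\varepsilon_q$ as $b\downarrow1$ with
$1\leq\sigma\leq b$, and $0\leq\varepsilon_q\leq1/32$. Moreover, for
$0<\sigma\leq b$,
\begin{align}
 |\re Q_b(1-\sigma-\iu t)-Q_b(1-\sigma)|&\leq\tfrac12\Delta(\sigma,t)
 &&\text{for all }t,\label{eq:Q-left}\\
 |\re Q_b(\sigma+\iu t)-Q_b(\sigma)|&\leq\tfrac12\Delta(\sigma,t)
 &&\text{if }q(t)=0.\label{eq:Q-right}
\end{align}
\end{lemma}

\begin{proof}
The limit is $Q_1'(1)$ by dominated convergence. The Poisson formula for $\cS_1$
reads
\[
 Q_1(1-\delta)=\frac12\int_\RR
 \frac{\sin\pi\delta}{\cosh\pi t-\cos\pi\delta}\,q(t)\,dt,
\]
and differentiating at $\delta=0$ gives $Q_1'(1)=-\varepsilon_q$.

Put $D(\sigma,t)=\re Q_b(\sigma+\iu t)-Q_b(\sigma)$. Its derivative in $\sigma$ is
even in $t$ and vanishes at $t=0$. The bounds on $Q_b'$ and $Q_b'''$ therefore
give
\[
 |\partial_\sigma D|\leq\tfrac1{32}\min\{2,t^2/2\}\leq\tfrac12\omega(t).
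\]
We have $D(1-b,t)=0$ and $D(b,t)=q(t)$. Integrate from the appropriate edge over
a distance $b-\sigma$, and apply Lemma~\ref{lem:strip}(i).
\end{proof}

\subsection{The test function}

Let $0<\eta\leq1/6$, and put
\[
 a=1+\eta,\qquad\sigma_0=1+2\eta,\qquad b=1+3\eta.
\]
From now on we drop the subscript $b$. Define
\begin{align}
 P(s)&=-\log(b-s)-\log(b-1+s),\notag\\
 E(s)&=(a-s)\exp n\bigl(-H(s)+Q(s)+\eta s+\eta^2P(s)\bigr).
 \label{eq:E}
\end{align}
The term $P$ ensures that every $x$ has a saddle point to the left of $b$. Since
$H$ and $P$ are invariant under $s\mapsto1-s$,
\[
 E(s)G(s)=p_+(s)e^{n\Psi_+(s)},\qquad E(1-s)G(s)=p_-(s)e^{n\Psi_-(s)},
\]
where
\begin{align*}
 p_+(s)&=a-s,&\Psi_+(s)&=\Phi(s)+Q(s)+\eta s+\eta^2P(s),\\
 p_-(s)&=\eta+s,&\Psi_-(s)&=\Phi(s)+Q(1-s)+\eta(1-s)+\eta^2P(s).
\end{align*}
Both products are $O(|t|^{1-2\eta^2n})$, locally uniformly for $0<\sigma<b$.
For large $n$, then, $E$ is a test function, and the lines in \eqref{eq:f} may
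be moved anywhere in $0<\sigma<b$.

The points $1$ and $0$ lie at distance $3\eta$ from zeros of $Q$, so
$|Q(1)-Q(0)|\leq6\eta/32$. Hence, for large $n$,
\begin{equation}
 E(0)>0,\qquad
 \frac{E(1)}{E(0)}\geq\frac\eta{1+\eta}\,e^{n\eta/2}\geq2.
 \label{eq:E-ratio}
\end{equation}
Define the threshold $X=e^{n\Psi_+'(\sigma_0)}$. We have
$0<\eta^2P'(\sigma_0)\leq\eta$, so Lemmas~\ref{lem:strip}(iv) and~\ref{lem:Q} give
\begin{equation}
 \frac1n\log X=\Psi_+'(\sigma_0)\longrightarrow\ell-\varepsilon_q
 \qquad(\eta\downarrow0),
 \label{eq:threshold}
\end{equation}
uniformly in $\alpha$. Note that $\Psi_\pm$ depend on $n$ only through $\alpha$.

\subsection{Signs from saddle points}

\begin{lemma}
\label{lem:saddle}
Fix $\eta$. Let $(\Psi,p,I)$ be one of $(\Psi_-,p_-,\RR)$ and
$(\Psi_+,p_+,\RR\setminus J)$. If $q=0$, also allow $(\Psi_+,p_+,\RR)$. For
$0<\sigma<b$, put
\[
 v=\Psi'(\sigma),\qquad\delta=\min\{\sigma,b-\sigma\},\qquad
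 \mathcal M=\delta n^{-1/2}e^{n(\Psi(\sigma)-\sigma v)}.
\]
Then, as $n\to\infty$, uniformly in $\sigma$ and $\alpha$,
\begin{equation}
 \int_Ip(\sigma+\iu t)\,e^{n(\Psi(\sigma+\iu t)-(\sigma+\iu t)v)}\,dt
 =\mathcal M\bigl(\lambda\,p(\sigma)+o(1)\bigr),
\end{equation}
where $\lambda=(2\pi/\delta^2\Psi''(\sigma))^{1/2}$ lies between two positive
absolute multiples of $1$ and $1/\eta$.
\end{lemma}

\begin{proof}
Put $c=\eta^2/2$. For $t\in I$, Equations~\eqref{eq:Q-left}
and~\eqref{eq:Q-right} give
\[
 \Psi(\sigma)-\re\Psi(\sigma+\iu t)
 \geq\frac12\Delta(\sigma,t)+c\log\Bigl(1+\frac{t^2}{(b-\sigma)^2}\Bigr)
 \geq c\log\Bigl(1+\frac{t^2}{\delta^2}\Bigr).
\]
When $\delta=\sigma$, the last step uses Lemma~\ref{lem:strip}(i) and
$c\leq1/16$. Letting $t\to0$ shows that $\delta^2\Psi''(\sigma)\geq2c$.
Lemma~\ref{lem:strip}(iii), the bounds on $Q$, and the formula for $P$ give
$|\Psi^{(j)}(\sigma+\iu t)|\leq C\delta^{-j}$ for $j=2,3$. This proves the
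assertion about $\lambda$.

Substitute $t=\delta u/\sqrt n$ and divide by $\mathcal M$. The new domain
contains $|u|\leq\sqrt n$. By Taylor's theorem, the new integrand is
\[
 \bigl(p(\sigma)+O(|u|/\sqrt n)\bigr)
 \exp\Bigl(-\tfrac12\delta^2\Psi''(\sigma)u^2+O(|u|^3/\sqrt n)\Bigr).
\]
Its modulus is also at most $C(1+|u|)(1+u^2/n)^{-cn}$. This majorant decreases
with $n$, is integrable for $n\geq2/c$, and does not depend on $\sigma$ or
$\alpha$. So the tails are uniformly small, and the integral over a bounded
range approaches the Gaussian integral uniformly.
\end{proof}

The part of $f$ that comes from the raised band is the real function
\begin{equation}
 f_J(x)=\frac1{2\pi}\int_Jp_+(b+\iu t)\,e^{n\Psi_+(b+\iu t)}x^{-b-\iu t}\,dt.
 \label{eq:fJ}
\end{equation}

\begin{proposition}
\label{prop:signs}
If $\eta$ is small enough, then for all sufficiently large $n$:
\begin{enumerate}
\item[(i)] $f^*(x)>0$ for every $x>0$;
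\item[(ii)] $f(x)-f_J(x)<0$ for $x\geq X$;
\item[(iii)] $f(x)<0$ for $X\leq x\leq(2T^{2/5})^n$;
\item[(iv)] if $q=0$, then $f(x)<0$ for $x\geq X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $x=e^{nv}$. The derivative $\Psi_-'(\sigma)$ tends to $-\infty$ as
$\sigma\downarrow0$, because of the gamma factor. It tends to $+\infty$ as
$\sigma\uparrow b$, because of $P$. Thus $v=\Psi_-'(\sigma)$ for some
$\sigma\in(0,b)$. Since $p_-(\sigma)\geq\eta$, Lemma~\ref{lem:saddle} proves (i).

Now let $x\geq X$. Then $v=\Psi_+'(\sigma)$ for some $\sigma\in[\sigma_0,b)$, and
\[
 p_+(\sigma)\leq-\eta,\qquad\delta=b-\sigma\leq\eta.
\]
Lemma~\ref{lem:saddle} immediately gives (iv).

\emph{Negligible paths.}
Put $A(s)=\Phi(s)+Q(s)+\eta s$, so that $\Psi_+=A+\eta^2P$. Let $C_1$ be an
absolute bound for $|A''|$ on $[1,b]$. Say that a point $s=\sigma'+\iu t$, with
$\frac12\leq\sigma'\leq b$ and $t\in J$, is \emph{low} if
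\[
 \re\bigl(A(s)-sv\bigr)\leq A(\sigma)-\sigma v+C_1\eta^2.
\]
At every such point $|(b-s)(b-1+s)|\geq t^2\geq1$, whereas
$(b-\sigma)(b-1+\sigma)\leq3\delta$. A low point therefore satisfies
\[
 \bigl|e^{n(\Psi_+(s)-sv)}\bigr|
 \leq e^{n(\Psi_+(\sigma)-\sigma v)}\bigl(3e^{C_1}\delta\bigr)^{\eta^2n}.
\]
Take $\eta$ so small that $3e^{C_1}\eta\leq\frac12$. For large $n$, the last
factor is at most $3e^{C_1}\delta\,2^{1-\eta^2n}$, which is $o(\delta/\sqrt n)$.
So a path of bounded length consisting of low points contributes
$o(\mathcal M)$, uniformly in $x$.

Since $P'(\sigma)>0$, we have $A'(\sigma)<v$. Taylor's theorem then gives
\begin{equation}
 A(\sigma')-\sigma'v\leq A(\sigma)-\sigma v+C_1\eta^2
 \qquad(\sigma\leq\sigma'\leq b).
 \label{eq:low}
\end{equation}

\emph{Proof of} (ii).
Compute $f(x)$ on the line through $\sigma$, and move the two segments with
$t\in J$ to the line through $b$. They become $f_J(x)$. What remains is the
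integral over $\RR\setminus J$ in Lemma~\ref{lem:saddle}, divided by $2\pi$,
together with four horizontal segments at heights $\pm T$ and $\pm2T$. At these
heights $q(t)=0$, so \eqref{eq:Q-right} gives
$\re A(\sigma'+\iu t)\leq A(\sigma')$. By \eqref{eq:low}, the four segments are
low. Hence
\begin{equation}
 f(x)-f_J(x)=\frac{\mathcal M}{2\pi}\bigl(\lambda\,p_+(\sigma)+o(1)\bigr)<0.
 \label{eq:main-sign}
\end{equation}

\emph{Proof of} (iii).
Here $v\leq\log(2T^{2/5})$. By \eqref{eq:T} and $|Q'|\leq1/32$, we have
$\re A'(s)-v\geq2$ on the two rectangles $\frac12\leq\sigma'\leq b$, $t\in J$.
On their right sides, $\re A(b+\iu t)=A(b)+q(t)$. Therefore
\[
 \re\bigl(A(s)-sv\bigr)\leq A(b)-bv+q(t)-2(b-\sigma')
\]
throughout the rectangles. On the horizontal sides $q(t)=0$, and on the left
sides $q(t)\leq1\leq2(b-\frac12)$. By \eqref{eq:low} with $\sigma'=b$, all these
sides are low. Moving the contour of \eqref{eq:fJ} onto them shows that
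$f_J(x)=o(\mathcal M)$. Now (iii) follows from \eqref{eq:main-sign}.
\end{proof}

\section{The upper bounds}
\label{sec:closing}

The choice $q=0$ attains the exponent of the linear program. Any nonzero $q$
goes below it.

\begin{proof}[Proof of Theorem~\ref{thm:LP}]
Take $q=0$. For small $\eta$ and large $n$, Equation~\eqref{eq:E-ratio} and parts
(i) and (iv) of Proposition~\ref{prop:signs} show that $E$ is feasible at $X$.
By \eqref{eq:threshold}, letting first $n\to\infty$ and then $\eta\downarrow0$
gives $\frac1n\log\LP(r_1,r_2)\leq\ell+o(1)$.
Corollary~\ref{cor:LP-lower} is the reverse inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a nonzero $q$ as in Section~\ref{sec:construction}, and put
$\varepsilon=\varepsilon_q/2$. Then $0<\varepsilon\leq1/64$. Fix $\eta$ so small
that Proposition~\ref{prop:signs} applies and that, for every $\alpha$,
\[
 X\leq e^{n(\ell-\varepsilon)},\qquad A(b)\leq A(1)+1.
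\]
The first condition is possible by \eqref{eq:threshold}, and the second because
$A'$ is bounded on $[1,b]$ by an absolute constant. All of $T$, $q$,
$\varepsilon$, and $\eta$ are now absolute.

Let $n$ be large, and suppose that some class $\cC$ has
$x_\fa\geq e^{n(\ell-\varepsilon)}$ for every $\fa\in\cC$. Since
$\ell-\varepsilon>-2.1>-\log10$, Proposition~\ref{prop:tail} applies to $\cC$.
Let $\chi$ be the function that it provides.

Lemma~\ref{lem:summation}, Proposition~\ref{prop:signs}(i), and
Equation~\eqref{eq:E-ratio} give
\begin{equation}
 \sum_{\fa\in\cC}f(x_\fa)\geq\frac12\kappa G(1)E(1)
 =\frac\eta2\,\kappa\,e^{n\Psi_+(1)}.
 \label{eq:final-lower}
\end{equation}

On the other hand, $\chi=1$ on $[(2T^{2/5})^n,\infty)$. Parts (ii) and (iii) of
Proposition~\ref{prop:signs} therefore show that
\[
 f-\chi f_J=(1-\chi)f+\chi(f-f_J)\leq0\qquad\text{on }[X,\infty).
\]
For $t\in J$ we have $\re P(b+\iu t)\leq0\leq P(1)$, and so
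\[
 \re\Psi_+(b+\iu t)\leq A(b)+1\leq\Psi_+(1)+2.
\]
Also $|p_+(b+\iu t)|\leq3T$, and $J$ has length $2T$. Inserting \eqref{eq:fJ} and
applying Proposition~\ref{prop:tail}, we obtain
\begin{align}
 \sum_{\fa\in\cC}f(x_\fa)
 &\leq\frac{3T}{2\pi}\,e^{n(\Psi_+(1)+2)}\int_J
 \Bigl|\sum_{\fa\in\cC}\chi(x_\fa)x_\fa^{-b-\iu t}\Bigr|\,dt\notag\\
 &\leq\frac{T^2}\eta\,e^{-n}\,\kappa\,e^{n\Psi_+(1)}.
 \label{eq:final-upper}
\end{align}
The factor $\kappa$ is the only quantity here that depends on the field rather
than on its signature, and it cancels. Equations~\eqref{eq:final-lower}
and~\eqref{eq:final-upper} are incompatible once $e^n>2T^2/\eta^2$. Hence every
class contains an ideal with $x_\fa<e^{n(\ell-\varepsilon)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:disc}]
Combine Theorem~\ref{thm:main} with \eqref{eq:disc}. A field of root discriminant
at most $4\pi e^{\gamma+\varepsilon}$ then has degree less than $n_0$, and hence
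bounded discriminant. By Hermite's theorem there are finitely many such fields.
\end{proof}

\begin{thebibliography}{BCK10}

\bibitem[BCK10]{BCK10}
J.~Bourgain, L.~Clozel, and J.-P.~Kahane,
\emph{Principe d'Heisenberg et fonctions positives},
Ann. Inst. Fourier \textbf{60} (2010), 1215--1232.

\bibitem[HB88]{HB88}
D.~R. Heath-Brown,
\emph{The growth rate of the Dedekind zeta-function on the critical line},
Acta Arith. \textbf{49} (1988), 323--339.

\bibitem[Maz02]{Maz02}
A.-C. de la Maza,
\emph{Bounds for the smallest norm in an ideal class},
Math. Comp. \textbf{71} (2002), 1745--1758.

\bibitem[Mul60]{Mul60}
H.~P. Mulholland,
\emph{On the product of $n$ complex homogeneous linear forms},
J. London Math. Soc. \textbf{35} (1960), 241--250.

\bibitem[Neu99]{Neu99}
J.~Neukirch, \emph{Algebraic Number Theory}, Springer, 1999.

\bibitem[Odl77]{Odl77}
A.~M. Odlyzko,
\emph{Lower bounds for discriminants of number fields. II},
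T\^ohoku Math. J. \textbf{29} (1977), 209--216.

\bibitem[Odl90]{Odl90}
A.~M. Odlyzko,
\emph{Bounds for discriminants and related estimates for class numbers,
regulators and zeros of zeta functions: a survey of recent results},
S\'em. Th\'eor. Nombres Bordeaux (2) \textbf{2} (1990), 119--141.

\bibitem[Ope26]{OAI26}
OpenAI, \emph{Ten Advances in Mathematics and Theoretical Computer Science},
2026.

\bibitem[Poi77]{Poi77}
G.~Poitou,
\emph{Minorations de discriminants (d'apr\`es A.~M. Odlyzko)},
S\'eminaire Bourbaki 1975/76, Exp.~479, Lecture Notes in Math. 567, Springer,
1977.

\bibitem[Rog50]{Rog50}
C.~A. Rogers,
\emph{The product of $n$ real homogeneous linear forms},
Acta Math. \textbf{82} (1950), 185--208.

\bibitem[Sal26a]{Sal26a}
A.~Salmon,
\emph{The half-rate linear programming bound for binary codes is
$\frac12-\frac1\pi$}, arXiv:2609.03736.

\bibitem[Sal26b]{Sal26b}
A.~Salmon,
\emph{The rate of the Delsarte bound for binary codes and spheres},
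arXiv:2610.21263.

\bibitem[Zim81]{Zim81}
R.~Zimmert,
\emph{Ideale kleiner Norm in Idealklassen und eine Regulatorabsch\"atzung},
Invent. Math. \textbf{62} (1981), 367--380.

\end{thebibliography}

\end{document}
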